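\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\BZ{\mathbb Z}\def\BR{\mathbb R}\def\BC{\mathbb C}
\def\cF{\mathcal F}\def\cL{\mathcal L}\def\cZ{\mathcal Z}
\def\fa{\mathfrak a}\def\ve{\varepsilon}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\term}[1]{\textbf{#1}}

\begin{document}

\title{Hitchin representations into $SL_n(\BZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $n\ge 3$ and $g\ge 2$ the group $SL_n(\BZ)$ contains Zariski dense Hitchin surface groups of genus $g$, in infinitely many commensurability classes. Integral Hitchin representations were known for odd $n$ and for $n=4$. For $g\ge3$ we also show that they are Zariski dense in the $SL_n$-representation variety of the surface.

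The main tool is a torus frame in the sense of L\^e and Yu, which places a ring of functions between a polynomial ring and a Laurent polynomial ring over $\BZ$. It gives integral representations of a pair of pants with prescribed boundary eigenvalues, in any prescribed real component. We then double the pair of pants using units of alternating sign.
\end{abstract}

\maketitle

\section{Introduction}

We fix an integer $n\ge 3$ and write $\iota:GL_2(\BR)\to GL_n(\BR)$ for the $(n-1)$-st symmetric power. The closed oriented surface of genus $g\ge2$ is denoted by $S_g$, and its fundamental group by $\pi_g$.

\subsection{Closed surfaces}

A representation $\pi_g\to SL_n(\BR)$ is \term{Hitchin} if it can be deformed to a $GL_n(\BR)$-conjugate of $\iota\circ\rho_0$, where $\rho_0:\pi_g\to SL_2(\BR)$ is discrete and faithful \cite{Hit}. Hitchin representations are themselves discrete and faithful \cite{Lab,FG}. We call a representation \term{integral} if its image lies in $SL_n(\BZ)$.

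Does $SL_n(\BZ)$ contain a Hitchin surface group? The question comes up in the search for thin subgroups of lattices \cite{LRT,LT2} and in the study of integer points of higher Teichm\"uller spaces \cite{Wie}. For $SL_2(\BZ)$, which is virtually free, the answer is no. We show that this is the only exception, and that the genus can be prescribed.

\begin{thm}[Theorem \ref{t.closed}]\label{thm.1}
For all $n\ge3$ and $g\ge2$ there is a Hitchin representation $\pi_g\to SL_n(\BZ)$ whose image is Zariski dense in $SL_n$. The images of such representations form infinitely many classes up to commensurability and conjugation in $GL_n(\BR)$.
\end{thm}

For $n=3$, examples are due to Kac and Vinberg \cite{KV} and to Long, Reid and Thistlethwaite \cite{LRT}. Long and Thistlethwaite found examples for $n=4$ in \cite{LT1} and for all odd $n$ in \cite{LT2}. Audibert \cite{Aud} treated many other lattices, and Zshornack \cite{Zsh} obtained examples for even $n$ over larger rings of integers. The constructions for general odd $n$ apply $\iota$ to a cocompact arithmetic Fuchsian group and then bend. This cannot work for even $n$, where the image under $\iota$ of a cocompact Fuchsian group is never conjugate into $SL_n(\BZ)$. For even $n\ge6$ we know of no earlier integral Hitchin representation, of any genus and with any Zariski closure.

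Audibert, Douba, Lee and Marquis \cite{ADLM} constructed thin surface subgroups of $SL_n(\BZ)$ for all $n\geq3$. These come from linear reflection groups and are not Hitchin when $n\ge4$. The surface subgroup theorem of Kahn, Labourie and Mozes \cite{KLM} concerns uniform lattices and does not apply to $SL_n(\BR)$.

\subsection{Density of integral points}

Coccia and Litt \cite{CL} conjectured that integral points of character varieties become Zariski dense after passing to a suitable number field, and proved this for $SL_2$. We confirm their conjecture for $SL_n$ and projective curves of genus at least $3$. No field extension is needed, and one can stay inside the Hitchin locus.

\begin{thm}[Theorem \ref{t.dense}]\label{thm.2}
For $n\ge3$ and $g\ge3$, the integral Hitchin representations are Zariski dense in $\Hom(\pi_g,SL_n(\BC))$, and hence in the $SL_n$-character variety of $S_g$.
\end{thm}

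The restriction on $g$ comes from a theorem of Bridgeman, Canary and Labourie \cite{BCL} used in the proof.

\begin{conjecture}
Theorem \ref{thm.2} also holds for $g=2$.
\end{conjecture}

\subsection{The pair of pants}

To prove Theorem \ref{thm.1} we cut $S_2$ into two pairs of pants. A representation of a pair of pants is a pair of matrices $(A,C)$, with boundary holonomies $A$, $C$ and $CA$. Call a monic real polynomial of degree $n$ \term{admissible} if it has $n$ distinct positive roots whose product is $1$. Put $\ve=(-1)^{n-1}$ and
\[
\cL=\{(A,C)\in SL_n(\BR)^2\mid A,\ C,\ \ve CA\text{ have admissible characteristic polynomials}\}.
\]

\begin{thm}[Theorem \ref{t.pants}]\label{thm.3}
Let $p_1,p_2,p_3\in\BZ[x]$ be admissible, with $p_2(1)=0$. Every connected component of $\cL$ contains a pair $(A,C)\in SL_n(\BZ)^2$ for which $A$, $C$, $\ve CA$ have characteristic polynomials $p_1,p_2,p_3$.
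\end{thm}

The freedom to choose the $p_i$ is what allows us to glue over $\BZ$. Doubling inside the Hitchin component requires, for each boundary holonomy, a commuting matrix whose eigenvalues alternate in sign \cite{LM}. We choose $p_i$ so that $\BZ[x]/(p_i)$ has a unit with these signs. The hypothesis $p_2(1)=0$ cannot be met in degree $2$, and this is where $n\ge3$ enters.

\subsection{Torus frames}

The idea behind Theorem \ref{thm.3} comes from the work of L\^e and Yu on quantum traces \cite{LY}. They cut a surface into elementary pieces and find a \emph{quantum torus frame}: a family of minors which sandwiches the skein algebra between a quantum space and a quantum torus, over any ground ring. We use the commutative case. A \term{torus frame} of a commutative domain $\mathcal A\supset\BZ$ is an algebraically independent family $\phi_1,\dots,\phi_d\in\mathcal A$ such that
\begin{equation}\label{e.sandwich}
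\BZ[\phi_1,\dots,\phi_d]\subset \mathcal A\subset\BZ[\phi_1^{\pm1},\dots,\phi_d^{\pm1}].
\end{equation}
The real points of $\operatorname{Spec}\mathcal A$ where no $\phi_i$ vanishes form $2^d$ orthants. Each orthant contains a point where all $\phi_i=\pm1$, and this point is integral by \eqref{e.sandwich}. So we never have to find out which orthant is the Hitchin one.

The frames of \cite{LY} and the coordinates of \cite{FG} use full flags at the ends of the surface. They do not serve here, because an element of $SL_n(\BZ)$ with distinct positive eigenvalues preserves no rational full flag. We construct a frame from a single eigenvector and its iterates.

\subsection{Organization of the paper}

Section \ref{s.prelim} fixes notation and supplies the boundary polynomials. Section \ref{s.frame} constructs the frame. Sections \ref{s.pants}, \ref{s.closed} and \ref{s.dense} prove Theorems \ref{thm.3}, \ref{thm.1} and \ref{thm.2} respectively.

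\section{Notations, preliminaries}\label{s.prelim}

We recall what we need about Hitchin representations and prove three elementary lemmas on matrices.

\subsection{Loxodromic matrices}

A matrix $X\in SL_n(\BR)$ is \term{loxodromic} if its eigenvalues are real with distinct moduli. We order them as $|\lambda_1|>\dots>|\lambda_n|$ and put $\ell_i(X)=\log|\lambda_i|$. Let
\[
\fa=\{t\in\BR^n\mid t_1+\dots+t_n=0\},\qquad \fa^+=\{t\in\fa\mid t_1>\dots>t_n\}.
\]
The logarithms of the roots identify the set of admissible polynomials with the convex set $\fa^+$. For $t\in\fa$, let $h_X(t)$ and $J_X$ be the matrices acting on the $i$-th eigenline of $X$ by $e^{t_i}$ and by $(-1)^{i-1}$ respectively. These matrices and the $\ell_i(X)$ are real analytic in $X$.

A loxodromic $X$ is \term{generic} if a relation $\sum k_i\ell_i(X)=0$ with $k_i\in\BZ$ forces $k_1=\dots=k_n$. The powers of $X$ are then Zariski dense in the maximal torus of $SL_n(\BC)$ containing $X$.

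\subsection{Hitchin representations}

The restriction of a Hitchin representation to a subgroup of finite index is clearly Hitchin. The following is due to Labourie \cite{Lab}. The inequality in (b) expresses the Anosov property, see also \cite{GW}.

\begin{theorem}\label{t.Lab}
Let $\rho:\pi_g\to SL_n(\BR)$ be Hitchin.
\begin{enumerate}
\item[(a)] $\rho$ is discrete, faithful and irreducible.
\item[(b)] There is $c>0$ such that, for every $\gamma\ne1$, the matrix $X=\rho(\gamma)$ is loxodromic and $\ell_i(X)-\ell_{i+1}(X)\ge c\,(\ell_1(X)-\ell_n(X))$ for all $i<n$.
\item[(c)] There is an equivariant map from $\partial\pi_g$ to the full flags of $\BR^n$ which sends distinct points to transverse flags, and sends the attracting point $\gamma^+$ of each $\gamma\neq1$ to the attracting flag of $\rho(\gamma)$.
\end{enumerate}
\end{theorem}

\subsection{Prescribing the characteristic polynomial}

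Let $R$ be a commutative ring, $X\in\Mat_d(R)$, and $e$ a standard basis vector of $R^d$. Define
\[
K(X,e)=\det(e,Xe,\dots,X^{d-1}e).
\]
The row of $X$ with the same index as $e$ is called the \term{$e$-row}. The next lemma is the classical pole placement theorem of control theory.

\begin{lemma}\label{l.pole}
$K(X,e)$ does not depend on the $e$-row of $X$. If it is a unit and $p\in R[x]$ is monic of degree $d$, then exactly one choice of the $e$-row gives characteristic polynomial $p$. For $R=\BR$ this row depends continuously on $p$ and on the other rows.
\end{lemma}

\begin{proof}
Changing the $e$-row replaces $X$ by $X+e\eta$ for a row vector $\eta$. This changes $X^ie$ by a combination of the $X^je$ with $j<i$, which proves the first claim. Next,
\[
\det(x-X-e\eta)=\det(x-X)-\eta\operatorname{adj}(x-X)e,\qquad
\operatorname{adj}(x-X)e=\sum_{i=0}^{d-1}x^{d-1-i}b_i,
\]
where $b_i-X^ie$ is a combination of the $X^je$ with $j<i$. So the condition on $\eta$ is a linear system with determinant $K(X,e)$.
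\end{proof}

\subsection{Jacobi polynomials}

For integers $a_i$, let $[a_1,\dots,a_k]$ be the symmetric tridiagonal matrix with diagonal $a_1,\dots,a_k$ and with all entries next to the diagonal equal to $1$. Call it \term{special} if it is positive definite of determinant $1$. In this paper a \term{Jacobi polynomial} means the characteristic polynomial of a special matrix of size $n$.

\begin{lemma}\label{l.unit}
A Jacobi polynomial $p$ is admissible. There is $f\in\BZ[x]$ which is a unit in $\BZ[x]/(p)$ and has sign $(-1)^{i-1}$ at the $i$-th largest root of $p$.
\end{lemma}

\begin{proof}
Let $f_k$ be the characteristic polynomial of $[a_1,\dots,a_k]$, so that $f_0=1$, $f_n=p$, and $f_k=(x-a_k)f_{k-1}-f_{k-2}$. It is a standard consequence of this recursion that the roots of $f_n$ are simple and strictly interlaced by those of $f_{n-1}$. The recursion also gives the equality of ideals $(f_n,f_{n-1})=(f_1,f_0)=\BZ[x]$. Take $f=f_{n-1}$.
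\end{proof}

\begin{lemma}\label{l.poly}
For each $n\ge3$ there are Jacobi polynomials $P$ and $Q$ such that
\begin{enumerate}
\item[(a)] $Q(1)=0$;
\item[(b)] $P$ is irreducible over $\mathbb Q$, and every real matrix with characteristic polynomial $P$ is generic.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking the Schur complement of a diagonal entry $1$, and changing signs of basis vectors, we see that $[1,a,\dots]$ is special if and only if $[a-1,\dots]$ is, and that $[\dots,a,1,b,\dots]$ is special if and only if $[\dots,a-1,b-1,\dots]$ is.

(a) The matrices $[1]$ and $[1,2,2,2]$ are special and have eigenvalue $1$. Suppose $T=[a_1,\dots,a_k]$ has both properties, and let $d=\det[a_2,\dots,a_k]$, with $d=1$ if $k=1$. Then $[d+1,a_1,\dots,a_k]$ has determinant $1$ and positive trailing principal minors, so it is special. Hence so is $T'=[1,d+2,a_1,\dots,a_k]$. Moreover $\det(T'-I)=-\det(T-I)=0$. By induction we reach every size except $2$.

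(b) Write $n-2=a+b$ with $b\in\{a,a+1\}$, and let $T_{a,b}=[3^a,2,1,3^b]$, where exponents denote repetition. If $b\geq1$, eliminating the entry $1$ gives $T_{b-1,a}$ in reverse order. Since $T_{0,0}$ is special, so is $T_{a,b}$. Let $P$ be its characteristic polynomial.

Deleting from $T_{a,b}-I$ the row and column of its zero diagonal entry leaves $[2^a,1]\oplus[2^b]$, which is positive definite. By interlacing, $P$ has $n-1$ roots greater than $1$, and so its last root $\lambda_n$ is less than $1$. A non-constant monic integer factor of $P$ has constant term $\pm1$, so it vanishes at $\lambda_n$. Thus $P$ is irreducible.

For genericity we use the usual argument for Pisot numbers \cite{Mig}. Suppose $\prod\lambda_i^{k_i}=1$. After applying a Galois automorphism we may assume that $k_n$ is the smallest exponent. Then $\prod_{i<n}\lambda_i^{k_i-k_n}=1$, which forces $k_i=k_n$ for all $i$.
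\end{proof}

\section{A torus frame for matrices}\label{s.frame}

We construct a torus frame for the ring of functions on $s\times(s+1)$ matrices, where $s\ge1$. It contains the two determinants to which Lemma \ref{l.pole} will be applied. In this section $R$ is any commutative ring.

\subsection{Main results of section}

For $y\in R^s$ let $(0,y)$ and $(y,0)$ be the columns in $R^{s+1}$ obtained by adding a zero at the top and at the bottom respectively. Given $y_1,\dots,y_s,z_1,\dots,z_s\in R^s$, define vectors of $R^{s+1}$ by
\begin{equation}\label{e.hat}
\hat y_1=(1,0,\dots,0),\quad \hat y_{j+1}=(0,y_j),\qquad
\hat z_1=(0,\dots,0,1),\quad \hat z_{k+1}=(z_k,0).
\end{equation}
An $s\times(s+1)$ matrix $M$ determines such vectors recursively by
\begin{equation}\label{e.Krylov}
y_j=M\hat y_j,\qquad z_k=M\hat z_k\qquad(1\le j,k\le s).
\end{equation}
We call $Y=(y_1,\dots,y_s)$ and $Z=(z_1,\dots,z_s)$ the \term{Krylov matrices} of $M$.

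Write $y[r]$ for the $r$-th entry of a column $y$ \emph{counted from the bottom}, and $y[a,b]$ for the subcolumn of entries with $a\le r\le b$. For any two $s\times s$ matrices $Y,Z$, and for $j,k\ge0$ with $t=j+k$, define
\begin{align*}
D_{j,k}&=\det\big(y_1[1,t],\dots,y_j[1,t],\ z_1[1,t],\dots,z_k[1,t]\big), && t\le s,\\
E_{j,k}&=\det\big(y_1[2,t+1],\dots,y_j[2,t+1],\ z_1[1,t],\dots,z_k[1,t]\big), && t\le s-1.
\end{align*}
Thus $D_{0,0}=1$ and $E_{0,k}=D_{0,k}$. The family
\[
\cF=\{D_{j,k}\mid (j,k)\ne(0,0)\}\cup\{E_{j,k}\mid j\ge1\}
\]
has $s(s+1)$ members. Through \eqref{e.Krylov} they are elements of the polynomial ring $\BZ[M]$ in the entries of $M$.

\begin{theorem}\label{t.frame}
For every assignment of units of $R$ to the members of $\cF$, there is exactly one $s\times(s+1)$ matrix $M$ over $R$ at which $\cF$ takes these values.
\end{theorem}

\begin{corollary}\label{c.orthant}
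The family $\cF$ is a torus frame of $\BZ[M]$. Every connected component of the set of real matrices $M$ at which no member of $\cF$ vanishes contains an integer matrix at which all members of $\cF$ equal $\pm1$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{t.frame} to the Laurent polynomial ring over $\BZ$ with one variable for each member of $\cF$. By uniqueness, the resulting matrix specializes to the solution over any ring. Hence $\cF$ is an isomorphism, defined over $\BZ$, from its non-vanishing locus onto the split torus of dimension $s(s+1)$. Both claims follow.
\end{proof}

\begin{example}
For $s=1$ the frame consists of the two entries of $M$. For $s=2$, write $M=(m_{ij})$ and let $\Delta_{ij}$ be its minor on the columns $i,j$. Up to sign the frame is
\[
m_{11},\quad m_{21},\quad m_{23},\quad \Delta_{13},\quad
m_{11}\Delta_{12}+m_{21}\Delta_{13},\quad m_{13}\Delta_{13}+m_{23}\Delta_{23}.
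\]
\end{example}

\begin{remark}
As functions of $(Y,Z)$, the $D_{j,k}$ are the Fock--Goncharov minors of a triple of flags \cite{FG}. Minors of Krylov matrices also appear as cluster variables in \cite{GSV}.
\end{remark}

\subsection{From the frame to two flags}

Call two pairs $(Y,Z)$ \term{equivalent} if one is obtained from the other by multiplying $Y$ and $Z$ on the right by upper unitriangular matrices. Equivalent pairs have the same values of $\cF$.

\begin{lemma}\label{l.pairs}
Every assignment of units to $\cF$ is realized by exactly one equivalence class of pairs $(Y,Z)$.
\end{lemma}

\begin{proof}
If all $D_{j,0}$ and $D_{0,k}$ are units, the class has a unique representative with $y_j[r]=z_j[r]=0$ for $r<j$. We solve for the other entries one row at a time, for $r=1,\dots,s$, in the following order.
\begin{enumerate}
\item For $j=1,\dots,r-1$, use $E_{j,r-1-j}$ to find $y_j[r]$. The cofactor of this entry is $\pm E_{j-1,r-1-j}$.
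\item Use $D_{r,0}$ to find $y_r[r]$. The cofactor is $\pm D_{r-1,0}$.
\item For $k=1,\dots,r$, use $D_{r-k,k}$ to find $z_k[r]$. The cofactor is $\pm D_{r-k,k-1}$.
\end{enumerate}
At each step the other entries of the determinant are already known, and the cofactor is a unit. So the step has a unique solution. Each member of $\cF$ is used exactly once.
\end{proof}

\subsection{From two flags to a matrix}

We write $Y_j=\la y_1,\dots,y_j\ra$ for the $R$-span, and similarly $Z_k$, $\hat Y_j$, $\hat Z_k$.

\begin{lemma}\label{l.basis}
Suppose $y_1,\dots,y_j,z_1,\dots,z_{d-j}$ is a basis of $R^d$ for each $0\le j\le d$. Then there is a basis $w_1,\dots,w_d$ with $w_j\in y_j+Y_{j-1}$ and $Z_k=\la w_{d-k+1},\dots,w_d\ra$ for all $j,k$.
\end{lemma}

\begin{proof}
Let $w_j$ be the second component of $y_j$ in $R^d=Y_{j-1}\oplus Z_{d-j+1}$. Then $\la w_{d-k+1},\dots,w_d\ra$ is contained in $Z_k$. Both are complements of $Y_{d-k}$, so they are equal.
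\end{proof}

\subsection{Proof of Theorem \ref{t.frame}}

By Lemma \ref{l.pairs} it is enough to show the following. If $\cF$ takes unit values on $(Y,Z)$, then exactly one $M$ has Krylov matrices equivalent to $(Y,Z)$.

Define $\hat y_j,\hat z_k$ from $(Y,Z)$ by \eqref{e.hat}. A unitriangular change of the $y_j$ induces a unitriangular change of the $\hat y_j$, and likewise for $Z$. So, by induction on $j$ and $k$, the requirement on $M$ is equivalent to
\begin{equation}\label{e.cond}
M\hat y_j\in y_j+Y_{j-1},\qquad M\hat z_k\in z_k+Z_{k-1}\qquad(1\le j,k\le s).
\end{equation}

Since the $D_{j,s-j}$ are units, Lemma \ref{l.basis} gives a basis $w_1,\dots,w_s$ of $R^s$ adapted to $Y$ and $Z$. For $j+k=s+1$, expansion along the columns $\hat y_1$ and $\hat z_1$ gives
\[
\pm\det(\hat y_1,\dots,\hat y_j,\hat z_1,\dots,\hat z_k)=
\begin{cases}
E_{j-1,k-1},& j,k\ge1,\\
D_{s,0},&k=0,\\
D_{0,s},&j=0.
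\end{cases}
\]
These are units too, so there is a basis $\hat w_1,\dots,\hat w_{s+1}$ of $R^{s+1}$ adapted to the $\hat y_j$ and $\hat z_k$. In these bases the two halves of \eqref{e.cond} read
\begin{align*}
M\hat w_i&\in w_i+\la w_1,\dots,w_{i-1}\ra,&&1\le i\le s,\\
M\hat w_i&\in \beta_iw_{i-1}+\la w_i,\dots,w_s\ra,&&2\le i\le s+1.
\end{align*}
Here the unit $\beta_i$ represents the isomorphism $\hat Z_k/\hat Z_{k-1}\to Z_k/Z_{k-1}$, $\hat z_k\mapsto z_k$, for $k=s+2-i$. The unique solution is $M\hat w_i=w_i+\beta_iw_{i-1}$, with the convention $w_0=w_{s+1}=0$. \qed

\section{Integral points, the pair of pants case}\label{s.pants}

We use the frame to parametrize representations of the pair of pants with given boundary eigenvalues. In this section $s=n-2$ and $m=n-1$, and the rows and columns of $n\times n$ matrices are numbered $0,\dots,m$.

\subsection{Main result of section}

\begin{theorem}\label{t.pants}
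Let $p_1,p_2,p_3\in\BZ[x]$ be admissible, with $p_2(1)=0$, and let $\Omega$ be a connected component of $\cL$. There is $(A,C)\in\Omega\cap SL_n(\BZ)^2$ such that $A$, $C$, $\ve CA$ have characteristic polynomials $p_1,p_2,p_3$.
\end{theorem}

\subsection{A parametrization}\label{ss.param}

Fix $j\in\{1,\dots,n\}$. Let $M$ be a real $s\times(s+1)$ matrix at which no member of $\cF$ vanishes. Let $q=(q_1,q_2,q_3)$ be a triple of admissible polynomials, and let $\mu$ be the $j$-th largest root of $q_2$. We apply Lemma \ref{l.pole} three times.

\smallskip
(i) Let $C'$ be the $m\times m$ matrix whose first $s$ rows form $M$ and whose characteristic polynomial is $q_2(x)/(x-\mu)$. To see that it exists, set the last row to zero. The iterates of the last basis vector are then $\hat z_1,\dots,\hat z_m$, so the determinant in Lemma \ref{l.pole} is $\pm D_{0,s}$. Note that $\det C'=\mu^{-1}$.

(ii) Let $A$ be the $n\times n$ matrix whose rows $1,\dots,m$ form $(I_m\mid0)$ and whose characteristic polynomial is $q_1$. Here $K(A,e_0)=1$.

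(iii) Let $B$ be the $n\times n$ matrix whose rows $1,\dots,m$ form $(C'\mid 0)$ and for which $\ve B$ has characteristic polynomial $q_3$. If row $0$ is set to zero, induction gives $B^ie_0=(0,C'\hat y_i)$ for $1\le i\le m$, because for $i<m$ the first $m$ entries of this vector form $(0,M\hat y_i)=\hat y_{i+1}$. Hence
\[
K(\ve B,e_0)=\pm\det C'\cdot\det(\hat y_1,\dots,\hat y_m)=\pm\mu^{-1}D_{s,0}.
\]

Put $C=BA^{-1}$ and $\Psi(M,q)=(A,C)$. Comparing rows $1,\dots,m$ in $CA=B$, and using $\det A=\det B=1$, we find
\[
C=\begin{pmatrix}\mu&*\\0&C'\end{pmatrix}.
\]
So $A$, $C$, $\ve CA$ have characteristic polynomials $q_1,q_2,q_3$, and $\Psi$ is a continuous map into $\cL$.

\begin{lemma}\label{l.integral}
If $M$ and the $q_i$ have integer coefficients, $\mu=1$, and $D_{s,0},D_{0,s}\in\{\pm1\}$, then $\Psi(M,q)\in SL_n(\BZ)^2$.
\end{lemma}

\begin{proof}
The three determinants in (i)--(iii) are $\pm1$, so Lemma \ref{l.pole} applies over $\BZ$.
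\end{proof}

\begin{lemma}\label{l.onto}
Every connected component $\Omega$ of $\cL$ contains a $GL_n(\BR)$-conjugate of some $\Psi(M,q)$.
\end{lemma}

\begin{proof}
Let $V$ be the variety of pairs $(A,C)\in SL_n\times SL_n$ such that $C$ preserves the line $\la e_0\ra$. It is smooth and irreducible. Suppose $K(A,e_0)\neq0$. The matrix of type (ii) with the same characteristic polynomial as $A$ also has $e_0$ as a cyclic vector. So it equals $G^{-1}AG$ for a unique invertible $G$ with $Ge_0=e_0$, and $G$ depends rationally on $A$. Let $M(A,C)$ be the submatrix of $G^{-1}CG$ in rows $1,\dots,s$ and columns $1,\dots,m$.

For $(A,C)=\Psi(M,q)$ we have $G=I$ and $M(A,C)=M$. Therefore the locus where $K(A,e_0)\ne0$ and no member of $\cF$ vanishes at $M(A,C)$ is a non-empty Zariski open subset $V^\circ\subset V$.

The component $\Omega$ is open, and it is invariant under conjugation by the connected group $SL_n(\BR)$. So the pairs in $\Omega$ for which $\la e_0\ra$ is the $j$-th eigenline of $C$ form a non-empty open subset of $V(\BR)$. Such a subset is Zariski dense, so it contains a point $(A,C)$ of $V^\circ$. Let $q$ be the triple of characteristic polynomials of $A,C,\ve CA$. The uniqueness in Lemma \ref{l.pole}, applied in (i)--(iii), shows that $(G^{-1}AG,G^{-1}CG)=\Psi(M(A,C),q)$.
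\end{proof}

\subsection{Proof of Theorem \ref{t.pants}}

Choose $j$ so that $1$ is the $j$-th largest root of $p_2$. Both components of $GL_n(\BR)$ meet $GL_n(\BZ)$. So by Lemma \ref{l.onto} there are $G\in GL_n(\BZ)$ and $(M,q)$ such that $G\,\Psi(M,q)\,G^{-1}\in\Omega$.

By Corollary \ref{c.orthant} we can move $M$, keeping $\cF$ non-zero, to an integer matrix $M_1$ at which all members of $\cF$ equal $\pm1$. At the same time we move $q$ to $p=(p_1,p_2,p_3)$ through admissible triples. Applying $\Psi$ gives a path in $\cL$, so $G\,\Psi(M_1,p)\,G^{-1}\in\Omega$. This pair is integral by Lemma \ref{l.integral}. \qed

\section{Integral points, the closed case}\label{s.closed}

We first double an integral pair of pants. We then bend the result by units, as is done for odd $n$ in \cite{LT2,Aud}.

\subsection{Main result of section}

Let $P,Q$ be the polynomials of Lemma \ref{l.poly}. From now on, \term{curve} means non-separating simple closed curve.

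\begin{theorem}\label{t.closed}
Let $n\ge3$ and $g\ge2$.
\begin{enumerate}
\item[(a)] There are a Hitchin representation $\rho:\pi_g\to SL_n(\BZ)$ and a curve $\gamma$ such that $\rho(\gamma)$ has characteristic polynomial $P$.
\item[(b)] Every $\rho$ as in (a) has Zariski dense image.
\item[(c)] The images of the representations in (a) form infinitely many classes up to commensurability and conjugation in $GL_n(\BR)$.
\end{enumerate}
\end{theorem}

\subsection{Doubling}\label{ss.double}

The following is the Hitchin double of Labourie and McShane \cite{LM}, with twisting allowed. Let $F=\la a,c\ra$ be the fundamental group of a pair of pants, with boundary elements $\gamma_1=a$, $\gamma_2=c$, $\gamma_3=ca$. Let $F'$ be a second copy of $F$. Since $S_2$ is the double of the pair of pants,
\[
\pi_2=\la F,F',\sigma_1,\sigma_2,\sigma_3\mid \sigma_1=1,\ \sigma_i\gamma_i'\sigma_i^{-1}=\gamma_i\ra .
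\]
Let $\theta:F\to SL_n(\BR)$ be a representation. Let $U_1,U_2,U_3\in GL_n(\BR)$ have equal determinants, with $U_i$ commuting with $\theta(\gamma_i)$. Then
\[
w\mapsto\theta(w),\qquad w'\mapsto U_1\theta(w)U_1^{-1}\quad(w\in F),\qquad \sigma_i\mapsto U_iU_1^{-1}
\]
defines a representation $\mathsf D(\theta;U_1,U_2,U_3):\pi_2\to SL_n(\BR)$. It depends continuously on $\theta$ and the $U_i$. The same formulas make sense for $2\times2$ matrices.

\subsection{Proof of Theorem \ref{t.closed}(a)}

Take a hyperbolic pair of pants with geodesic boundary. Lift its holonomy to $\theta_0:F\to SL_2(\BR)$ so that $a$ and $c$ have positive traces. It is classical that $ca$ then has trace less than $-2$. So $\iota\circ\theta_0$ is a point of $\cL$.

Let $r_i$ act by $1$ and $-1$ on the first and second eigenlines of $\theta_0(\gamma_i)$. On the hyperbolic plane, $r_i$ is the reflection in the axis of $\theta_0(\gamma_i)$. Hence $\mathsf D(\theta_0;r_1,r_2,r_3)$ lifts the holonomy of the doubled hyperbolic surface, and it is discrete and faithful. Note that $\iota(r_i)=J_{\iota\theta_0(\gamma_i)}$.

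It follows by continuity that
\begin{equation}\label{e.double}
\mathsf D\big(\theta;J_{\theta(\gamma_1)},J_{\theta(\gamma_2)},J_{\theta(\gamma_3)}\big)
\end{equation}
is Hitchin for every $\theta$ in the component $\Omega$ of $\cL$ containing $\iota\circ\theta_0$. By Theorem \ref{t.pants}, choose an integral $\theta=(A,C)\in\Omega$ such that $X_1=A$, $X_2=C$, $X_3=\ve CA$ have characteristic polynomials $P,Q,P$.

Lemma \ref{l.unit} gives $f_i\in\BZ[x]$ such that $U_i=f_i(X_i)$ lies in $GL_n(\BZ)$ and has the same sign as $J_{X_i}=J_{\theta(\gamma_i)}$ on each eigenline. Since $|\det U_i|=1$, we have $U_i=J_{X_i}h_{X_i}(t_i)$ for some $t_i\in\fa$. The matrices $J_{X_i}h_{X_i}(\tau t_i)$, $0\le\tau\le1$, all have the same determinant. They give a path from \eqref{e.double} to $\mathsf D(\theta;U_1,U_2,U_3)$. The latter representation is therefore Hitchin, and it is integral. This proves (a) for $g=2$, with $\gamma=\gamma_1$.

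For $g>2$, restrict to the kernel of the map $\pi_2\to\BZ/(g-1)$ given by algebraic intersection with $\gamma_1$. The corresponding cover has genus $g$, and $\gamma_1$ lifts to a non-separating simple closed curve in it. \qed

\subsection{Proof of Theorem \ref{t.closed}(b)}

Let $H$ be the identity component of the Zariski closure of $\rho(\pi_g)$ in $SL_n(\BC)$. Work in a real eigenbasis $v_1,\dots,v_n$ of $\rho(\gamma)$. Since $\rho(\gamma)$ is generic, $H$ contains the diagonal torus. Its Lie algebra is therefore spanned by the traceless diagonal matrices and some of the elementary matrices $e_{ij}$.

Write $i\preceq j$ if $i=j$ or $e_{ij}\in\operatorname{Lie}H$. This relation is transitive. For each $j$, the real subspace $\la v_i\mid i\preceq j\ra$ is thus invariant under $\rho(\pi_g)\cap H$. This subgroup has finite index, so it is irreducible by Theorem \ref{t.Lab}(a). Hence $i\preceq j$ for all $i,j$, and $H=SL_n(\BC)$. \qed

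\subsection{Bending}\label{ss.bend}

For each curve $\gamma$, fix a presentation of $\pi_g$ as an HNN extension of $\pi_1(S_g\setminus\gamma)$, with stable letter $\sigma$ such that $\sigma\gamma\sigma^{-1}$ represents the other boundary component. Let $\rho$ be a representation, and let $h\in SL_n(\BC)$ commute with $\rho(\gamma)$. Define $\rho^h$ to agree with $\rho$ on $\pi_1(S_g\setminus\gamma)$ and to send $\sigma$ to $\rho(\sigma)h$. For $h=\rho(\gamma)^k$ this is $\rho$ composed with the $k$-th power of a Dehn twist.

If $\rho$ is Hitchin and $t\in\fa$, put $\Phi_\gamma^t\rho=\rho^h$ with $h=h_{\rho(\gamma)}(t)$. This is real analytic in $(t,\rho)$, and it is Hitchin because $\fa$ is connected.

\begin{lemma}\label{l.asymp}
Let $\rho$ be Hitchin, let $t\in\fa^+$, and let $\delta$ be a curve crossing $\gamma$ exactly once. For a suitable orientation of $\delta$,
\[
\ell_i\big((\Phi^{\tau t}_\gamma\rho)(\delta)\big)=\tau t_i+O(1)\qquad\text{as }\tau\to+\infty.
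\]
\end{lemma}

\begin{proof}
We may take $\delta=w\sigma$ with $w\in\pi_1(S_g\setminus\gamma)$. The matrix in question is then $X_\tau=\rho(\delta)h_{\rho(\gamma)}(\tau t)$. Let $\gamma^\pm\in\partial\pi_g$ be the fixed points of $\gamma$. We have $\delta\gamma^+\ne\gamma^-$, since otherwise $\delta$ would reverse the axis of $\gamma$ and have finite order. By Theorem \ref{t.Lab}(c), the leading principal minors $d_1,\dots,d_n$ of $\rho(\delta)$, in the ordered eigenbasis of $\rho(\gamma)$, are non-zero.

As $\tau\to\infty$, the operator $e^{-\tau(t_1+\dots+t_k)}\Lambda^kX_\tau$ tends to an operator of rank one and trace $d_k$. Taking spectral radii gives $(\ell_1+\dots+\ell_k)(X_\tau)=\tau(t_1+\dots+t_k)+O(1)$ for every $k$.
\end{proof}

\subsection{Proof of Theorem \ref{t.closed}(c)}

For the image $\Gamma$ of a Hitchin representation, define
\[
\kappa(\Gamma)=\inf_{X\in\Gamma\setminus\{1\}}\frac{\ell_1(X)-\ell_2(X)}{\ell_1(X)-\ell_n(X)}.
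\]
By Theorem \ref{t.Lab}(b), $\kappa(\Gamma)>0$. The ratio does not change when $X$ is replaced by a positive power or a conjugate. So $\kappa$ is invariant under commensurability and conjugation.

Take $\rho,\gamma$ as in (a), and put $A=\rho(\gamma)$. The ring $\BZ[A]$ is an order in a totally real field of degree $n$. By Dirichlet's unit theorem there is a lattice $\Lambda\subset\fa$ such that $h_A(t)\in SL_n(\BZ)$ for all $t\in\Lambda$. For these $t$, the representation $\Phi_\gamma^t\rho$ again satisfies (a). For $t\in\Lambda\cap\fa^+$, Lemma \ref{l.asymp} gives
\[
\limsup_{k\to\infty}\kappa\big((\Phi_\gamma^{kt}\rho)(\pi_g)\big)\le\frac{t_1-t_2}{t_1-t_n}.
\]
Since $n\ge3$, the right-hand side can be made arbitrarily small. So $\kappa$ takes infinitely many values on the images of the representations in (a). \qed

\section{Zariski density of integral points}\label{s.dense}

We show that the Zariski closure of the integral Hitchin representations contains enough bending deformations to fill an open set. Passing from Dehn twists to bending flows is a familiar device for $SL_2$, see \cite{GX,CL}. Here Lemma \ref{l.asymp} carries genericity from one curve to all the others.

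\subsection{Main result of section}

Let $\cZ$ be the Zariski closure in $\Hom(\pi_g,SL_n(\BC))$ of the set of integral Hitchin representations.

\begin{theorem}\label{t.dense}
If $n\ge3$ and $g\ge3$, then $\cZ=\Hom(\pi_g,SL_n(\BC))$.
\end{theorem}

We use the following known results.
\begin{enumerate}
\item[(F1)] The variety $\Hom(\pi_g,SL_n(\BC))$ is irreducible \cite{RBC}. It is smooth at irreducible representations, in particular at Hitchin ones.
\item[(F2)] The Hitchin component is symplectic. The Hamiltonian flow of the function $L_\gamma(\rho)=\ell_1(\rho(\gamma))$ is $\tau\mapsto\Phi_\gamma^{\tau t}$ for a fixed $t\in\fa$ \cite{Gol}.
\item[(F3)] If $g\ge3$, the differentials $dL_\gamma$, with $\gamma$ ranging over non-separating simple closed curves, span the cotangent space at every point of the Hitchin component. This is the infinitesimal simple length rigidity of \cite{BCL}.
\item[(F4)] Any two curves are joined by a finite sequence of curves in which consecutive ones cross exactly once \cite[Chapter 4]{FM}.
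\end{enumerate}

\subsection{Families}

The set $\cZ$ is invariant under $\operatorname{Aut}(\pi_g)$. It is also invariant under conjugation by $SL_n(\BZ)$, and hence under conjugation by its Zariski closure $SL_n(\BC)$.

Fix $\rho$ and $\gamma_0$ as in Theorem \ref{t.closed}(a). A \term{family} is a real analytic map $u\mapsto\rho_u$, from some $\BR^N$ to the Hitchin representations lying in $\cZ$, which takes the value $\rho$ at $u=0$. A curve $\gamma$ is \term{free} in the family if no relation $\sum k_i\ell_i(\rho_u(\gamma))=0$, with integers $k_i$ not all equal, holds for every $u$. This does not depend on the orientation of $\gamma$. In the constant family, $\gamma_0$ is free by Lemma \ref{l.poly}(b).

\begin{lemma}\label{l.family}
Suppose $\gamma$ is free in a family $(\rho_u)$. Then $(t,u)\mapsto\Phi_\gamma^t\rho_u$ is a family. Every curve which is free in $(\rho_u)$, and every curve crossing $\gamma$ exactly once, is free in the new family.
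\end{lemma}

\begin{proof}
Outside a countable union of proper analytic subsets of $\BR^N$, the matrix $\rho_u(\gamma)$ is generic. Fix such a $u$. In the centralizer of $\rho_u(\gamma)$, the set of $h$ with $\rho_u^h\in\cZ$ is Zariski closed. It contains all powers of $\rho_u(\gamma)$, because $\cZ$ is invariant under Dehn twists. So it is the whole centralizer, and $\Phi_\gamma^t\rho_u\in\cZ$ for all $t\in\fa$. By continuity the same holds for every $u$.

Free curves stay free, as one sees by setting $t=0$. Let $\delta$ cross $\gamma$ once, and suppose that $\sum k_i\ell_i$ vanishes on $\delta$ throughout the new family. Lemma \ref{l.asymp} gives $\sum k_it_i=0$ for all $t\in\fa^+$, so the $k_i$ are equal.
\end{proof}

\subsection{Proof of Theorem \ref{t.dense}}

By (F3), choose curves $\delta_1,\dots,\delta_d$ such that the $dL_{\delta_i}$ span the cotangent space of the Hitchin component at $\rho$. Start from the constant family and apply Lemma \ref{l.family} along the sequences given by (F4). This yields a family in which all the $\delta_i$ are free. Applying the lemma $d$ more times, we see that $\cZ$ contains the image of the map
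\[
SL_n(\BR)\times\fa^d\to\Hom(\pi_g,SL_n(\BR)),\qquad
(G,t_1,\dots,t_d)\mapsto G\,\big(\Phi_{\delta_d}^{t_d}\cdots\Phi_{\delta_1}^{t_1}\rho\big)\,G^{-1}.
\]
By (F2) and the non-degeneracy of the symplectic form, this map is a submersion at $(I,0,\dots,0)$. So $\cZ$ contains a neighborhood of $\rho$ in the real points of the representation variety. By (F1), such a neighborhood is Zariski dense. \qed

\end{document}
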